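\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}

\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}\newcommand{\bB}{\mathbf B}
\newcommand{\bU}{\mathbf U}\newcommand{\bH}{\mathbf H}\newcommand{\bW}{\mathbf W}
\newcommand{\bX}{\mathbf X}\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\fE}{\mathfrak E}
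\newcommand{\tB}{\widetilde B}\newcommand{\tN}{\widetilde N}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}

\title[On the Alperin--McKay conjecture]{On the Alperin--McKay conjecture: a proof through Deligne--Lusztig cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} We prove the Alperin--McKay conjecture for all finite groups and all primes. By work of Sp\"ath, Ruhstorfer and others, the main task is to verify an inductive condition for groups of Lie type at odd non-defining primes. We show that the cohomology groups of a suitable Deligne--Lusztig variety are disjoint above every $d$-cuspidal pair. We then deform the endomorphism algebra, $\ell$-adically and compatibly with all automorphisms, to the group algebra of the normalizer of the Levi subgroup. Smith theory matches the characters of height zero. The method includes the bad primes.

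\tableofcontents

\section{Introduction}

Let $\ell$ be a prime. For an $\ell$-block $b$ of a finite group, let $\Irr_0(b)$ be its set of irreducible characters of height zero.

\begin{conj}[Alperin--McKay, \cite{Al}]\label{conj:AM}
Let $b$ be a block of a finite group $G$, with defect group $D$ and Brauer correspondent $b_D$ in $N_G(D)$. Then $|\Irr_0(b)|=|\Irr_0(b_D)|$.
\end{conj}

For abelian $D$, this equality would follow from the derived equivalence conjectured by Brou\'e \cite{Br}. For finite reductive groups, that equivalence should come from the cohomology of a Deligne--Lusztig variety with its braid group action \cite{BM,DM14}. Eteve \cite{Et} recently proved the first property required of these varieties, the disjointness of their cohomology groups. We show that this geometry also controls blocks whose defect groups are not abelian, where no such derived equivalence exists in general.

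Sp\"ath \cite{Sp13} reduced Conjecture \ref{conj:AM} to a statement on simple groups, the \emph{inductive Alperin--McKay condition} (Definition \ref{def:good}). Ruhstorfer \cite{Ru25} verified it for $\ell=2$. Our main result settles the other primes.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Every non-abelian finite simple group satisfies the inductive Alperin--McKay condition at every odd prime. Hence Conjecture \ref{conj:AM} holds for all finite groups and all primes.
\end{thm}

The proof rests on two uniform theorems. Let $\bG$ be a connected reductive group over $\mathbb F_q$ and $G$ its group of rational points. Let $\ell\nmid q$ be odd and let $d$ be the order of $q$ modulo $\ell$. To a $d$-split Levi subgroup $\bL$ we attach, in Section \ref{sec:braid}, a Deligne--Lusztig variety with total cohomology $H$. Put $N=N_G(\bL)$ and $Q=Z(\bL)^F_\ell$.

\begin{thm}[Theorem \ref{thm:disjoint} and Corollary \ref{cor:cusp}]\label{thm:B}
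Let $\lambda\in\Irr(L)$ be $d$-cuspidal. Then the $G$-modules $H^i\otimes_L\lambda$ are pairwise disjoint. The algebra $\End_G(H\otimes_L\lambda)$ is spanned by braid operators and has dimension $|N_\lambda/L|$.
\end{thm}

\begin{thm}[Theorem \ref{thm:bijection}]\label{thm:C}
Assume that $\bG$ is simple and simply connected, $G$ is quasi-simple and $\bL=C^\circ_\bG(Q)$. There is a bijection between the irreducible characters of $G$ and of $N$ lying above $d$-cuspidal characters of $L$. It is equivariant for automorphisms and preserves Clifford obstructions. It preserves character values modulo $\ell$ on the centralizer of $Q$, up to sign, also after extension to overgroups.
\end{thm}

The closest earlier results are the following.
\begin{enumerate}
\item The McKay conjecture, which is the sum of Conjecture \ref{conj:AM} over the blocks of maximal defect, is a theorem of Cabanes--Sp\"ath \cite{CS26}.
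\item For abelian $D$, Conjecture \ref{conj:AM} follows from the blockwise Alperin weight conjecture \cite{OA}, by \cite{KR,KM13}.
\item For odd $\ell$, the inductive condition was known for alternating groups and in defining characteristic at least $5$ \cite{Sp13}, for sporadic groups \cite{Bre}, for Suzuki and Ree groups \cite{Ma}, for cyclic blocks \cite{KS}, for blocks of maximal defect in type $A$ \cite{CS15}, and in types $A$, $B$, $C$ when $\ell\ge5$ \cite{Ru22b,BRu}.
\item Theorem \ref{thm:B} is Howlett--Lehrer theory \cite{HL80} when $d=1$. Disjointness is due to Lusztig \cite{Lu} for Coxeter varieties and to Eteve \cite{Et} for minimal $\bL$. Parametrizations like that of Theorem \ref{thm:C} were conjectured by Rossi \cite{Ro}.
\end{enumerate}

\begin{rque}
Theorem \ref{thm:A} depends on the classification of finite simple groups, on several of the results just listed (including the computations of \cite{Bre}), on the reduction to quasi-isolated blocks \cite{Ru22a}, and on the description of these blocks at bad primes \cite{En,KM13}. The preprint \cite{OA} is used only in Lemma \ref{lem:covers}, for exceptional covers of six simple groups.
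\end{rque}

The proof has four steps.
\begin{enumerate}
\item We bound the endomorphism algebra from above by a Mackey filtration. The idea of eliminating terms by positivity against an eigenvector is taken from \cite{Et}, which builds on \cite{HN}. Here it takes the form of a quantity that is monotone along folded galleries.
\item Integrality of Lefschetz numbers shows that the braid operators attain this bound.
\item The relations between these operators are congruent modulo $\ell$ to those of $N$. We interpolate between the two by a flat family, adapting Etingof's topological approach to flatness \cite{Eti}, and apply Tits' deformation argument.
\item We find a subgroup $Q$ as above which is stable under the automorphisms preserving the defect group. This fails for a few blocks with defect group $3^{1+2}$, which are reduced to $\SL_3$ and to $G_2$.
\end{enumerate}

\subsection{Notation and conventions}

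\subsubsection{Blocks} From now on $\ell$ is odd, $K$ is a large enough finite extension of $\mathbb Q_\ell$, and $\cO$ is its ring of integers. Unless stated otherwise, $\equiv$ is congruence modulo the maximal ideal of $\overline\cO$. Blocks are identified with idempotents, and $\Br_P$ is the Brauer homomorphism. If $P$ is an $\ell$-subgroup of a finite group $A$ and $f:A\to\cO$ is invariant under conjugation by $P$, then
\begin{equation}\label{eq:brauer}
f(xy)\equiv f(\Br_P(x)y)\qquad\text{for }x\in(\cO A)^P,\ y\in C_A(P).
\end{equation}

\subsubsection{Reductive groups} The group $\bG$ is connected reductive in characteristic $p\ne\ell$, with a Frobenius endomorphism $F$ over $\mathbb F_q$. We write $G=\bG^F$, $L=\bL^F$ and so on, and $\zeta=e^{2\pi i/d}$. We refer to \cite{BMM,CE} for $\Phi_d$-tori, $d$-split Levi subgroups and $d$-cuspidal characters.

\section{Preliminaries}

\subsection{The inductive condition}

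Let $G\unlhd A=GA'$ be finite groups and $G'=G\cap A'$. Let $\chi\in\Irr(G)$ and $\chi'\in\Irr(G')$ be invariant under $A$ and $A'$ respectively. Following \cite{NS,Sp18}, we write $(A,G,\chi)\ge_b(A',G',\chi')$ if $A'$ contains the centralizer in $A$ of a defect group of the block of $\chi'$, and there are associated projective representations $\cP$, $\cP'$ such that:
\begin{enumerate}
\item[(a)] their factor sets agree on $A'$, and they have the same scalars on $C_A(G)$;
\item[(b)] for $G\le J\le A$ and $\tr(\cQ\otimes\cP|_J)\in\Irr(J\mid\chi)$, the block of this character is induced from that of $\tr(\cQ\otimes\cP'|_{J\cap A'})$.
\end{enumerate}

\begin{defi}[{\cite[Definition 4.12]{Sp18}}]\label{def:good}
Let $b$ be a block of a quasi-simple group $G$, with defect group $D$, and let $\Gamma=\Aut(G)_{D,b}$. We call $b$ \emph{good} if $D$ is central or the following holds. There are a $\Gamma$-stable subgroup $N_G(D)\le M<G$ and a $\Gamma$-equivariant bijection $\chi\mapsto\chi'$ from $\Irr_0(b)$ to $\Irr_0(b_M)$, where $b_M$ is the Brauer correspondent in $M$. It preserves characters of $Z(G)$, and
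$$(\bar G\rtimes\Gamma_\chi,\bar G,\chi)\ge_b(\bar M\rtimes\Gamma_\chi,\bar M,\chi'),$$
where bars denote quotients by $Z(G)\cap\ker\chi$. A simple group is \emph{good}, or satisfies the inductive Alperin--McKay condition, if all blocks of its universal cover are good.
\end{defi}

\begin{thm}[{\cite{Sp13}, \cite[Theorems B and 7.1]{NS}}]\label{thm:NS}
Let $G\unlhd A$ be finite groups, and assume that all non-abelian simple groups involved in $G$ are good. For each block $b$ of $G$ with defect group $D$, there is an $N_A(D,b)$-equivariant bijection $\chi\mapsto\chi'$ from $\Irr_0(b)$ to $\Irr_0(b_D)$ with $(A_\chi,G,\chi)\ge_b(N_A(D)_\chi,N_G(D),\chi')$.
\end{thm}

\begin{lem}\label{lem:easy}
Let $G,b,D$ be as in Definition \ref{def:good}.
\begin{enumerate}
\item If $\Out(G)_b$ is cyclic, any equivariant bijection preserving characters of $Z(G)$ satisfies the condition $\ge_b$.
\item If $D$ is a Sylow subgroup and $C_G(D)\le DZ(G)$, such a bijection exists. If moreover the centralizer of $DZ(G)/Z(G)$ in $\Aut(G)$ is an $\ell$-group, then $b$ is good.
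\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is standard: both characters extend, and the extensions can be chosen in corresponding blocks \cite{KS}. In (2), the blocks of maximal defect of $G$ and $M$ are determined by characters of $Z(G)_{\ell'}$. So the inductive McKay condition, which holds for all simple groups \cite{CS26}, gives a bijection satisfying (a). Under the last assumption, $C_J(\bar D)/C_J(\bar G)$ is an $\ell$-group. Hence a block of $J$ not killed by $\Br_{\bar D}$ is determined by the blocks of $C_J(\bar G)$ that it covers, and (a) implies (b).
\end{proof}

\subsection{Split Levi subgroups}

Let $\bL$ be a $d$-split Levi subgroup of $\bG$. Let $\bS$ be the maximal $\Phi_d$-torus of $Z(\bL)$, so that $\bL=C_\bG(\bS)$. Put
$$N=N_G(\bL),\qquad W=N/L,\qquad Q=Q_\bL=Z(\bL)^F_\ell.$$

\begin{lem}\label{lem:lattice}
Let $\ell^a=(q^d-1)_\ell$. Then $S_\ell\cong\Xi/\ell^a\Xi$ for a $\Z_\ell W$-lattice $\Xi$, and $W$ acts faithfully on $S_\ell$. Suppose that $w\neq1$ is \emph{quadratic}, that is, $(w-1)^2$ kills $S_\ell$. Then $\ell^a=3$, $w^3=1$, and the $\langle w\rangle$-lattice $\Xi=X_*(\bS)\otimes\Z_3$ is a sum of copies of $\Z_3$ and $\Z_3[\sqrt[3]1]$.
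\end{lem}

\begin{proof}
Through $F/q$, the group $X_*(\bS)$ is a projective $\Z[\zeta]$-module on which $W$ acts faithfully. Take for $\Xi$ its completion at the prime $(\ell,q\zeta-1)$. Since $\ell$ is odd, $W$ acts faithfully on $\Xi/\ell\Xi$ by Minkowski's lemma. So a quadratic $w$ has order $\ell$. The indecomposable $\Z_\ell\langle w\rangle$-lattices are $\Z_\ell$, $\Z_\ell[\sqrt[\ell]1]$ and the free one. The last is never quadratic modulo $\ell^a$, and the second is so only if $\ell^a=3$.
\end{proof}

We call $\bL$ \emph{local} if $\bL=C^\circ_\bG(Q)$. In that case $N_G(Q)=N$, and $C_G(Q)=L$ by the lemma.

\subsection{Deligne--Lusztig varieties and braid actions}\label{sec:braid}

The following construction arranges the operators of \cite{BM,DM14} into a local system, in the manner of the braiding of Stokes data \cite{Boa}.

Let $V=V_\bL$ be the $q\zeta$-eigenspace of $F$ on $X_*(\bS)\otimes\mathbb C$. The nontrivial weights of $\bS$ on the Lie algebra of $\bG$ cut out hyperplanes in $V$. Let $V^{\rm reg}$ be their complement and $\Pi$ its fundamental group. For $v\in V^{\rm reg}$, put $\xi_v(\theta)=\mathrm{Re}(e^{i\theta}v)$. Call $\theta\in\mathbb R$ \emph{generic} if none of these weights vanishes on $\xi_v(\theta)$. The positive ones then define the unipotent radical $\bU(\theta)=\bU_v(\theta)$ of a parabolic subgroup with Levi complement $\bL$.

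Put $\Theta=2\pi/d$ if $d>1$ and $\Theta=0$ if $d=1$. Then $F\bU(\theta)=\bU(\theta+\Theta)$. Each weight changes sign once in an interval of length $\pi$. So generic angles $\theta\le\theta'\le\theta''\le\theta+\pi$ satisfy
\begin{equation}\label{eq:convex}
\bU(\theta)\cap\bU(\theta'')\subset\bU(\theta')=(\bU(\theta')\cap\bU(\theta))\,(\bU(\theta')\cap\bU(\theta'')).
\end{equation}
Let $Y_v(\theta)=\{g\bU(\theta): g^{-1}F(g)\in\bU(\theta)\,F\bU(\theta)\}$. We define transitions from $\theta$ to $\theta'$.
\begin{enumerate}
\item Let $d>1$ and $\theta\le\theta'\le\theta+\Theta$. Represent a point of $Y_v(\theta)$ by $g$ with $g^{-1}F(g)\in F\bU(\theta)$, and send it to $g\bU(\theta')$. By \eqref{eq:convex}, this gives well-defined and transitive morphisms $Y_v(\theta)\to Y_v(\theta')$. For $\theta'=\theta+\Theta$ the morphism is $F$, so all of them are universal homeomorphisms.
\item Let $d=1$ and $\theta\le\theta'\le\theta+\pi$. The cohomology of $Y_v(\theta)$ is $\cO Ge_\theta$, where $e_\theta$ is the averaging idempotent of $U(\theta)$. The transition is right multiplication by $e_{\theta'}$. It is invertible by \cite{HL94} and transitive by \eqref{eq:convex}.
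\end{enumerate}
By composition, the graded $(G,L)$-bimodules $H_c^*(Y_v(\theta),K)$ are identified for all generic $\theta$. Each identification involves finitely many groups $\bU_v(\theta)$, and these are constant for nearby $v$. We obtain a local system of bimodules $H_v$ on $V^{\rm reg}$. We denote a fibre by $H=H_\bL^\bG$, and put $R(\lambda)=H\otimes_{KL}\lambda$.

Let $\bM\supset\bL$ be $d$-split, let $v_0\in V_\bM^{\rm reg}$, and let $v$ be close to $v_0$. Away from the angles that are not generic for $v_0$, we have $\bU_v(\theta)=\bU_{v_0}(\theta)(\bU_v(\theta)\cap\bM)$. The usual transitivity isomorphism $(g,m)\mapsto gm$ commutes with transitions. It gives an isomorphism of local systems near $v_0$,
\begin{equation}\label{eq:trans}
H^\bG_v\cong H^\bG_{v_0}\otimes_{KM}H^\bM_v,
\end{equation}
which is compatible with conjugation by $N_M(\bL)$.

Let $\mathbb A$ be the group generated by the bijective endomorphisms of $\bG$ that commute with $F$. If $\sigma\in\mathbb A$ stabilizes $\bL$, it carries $H_v$ to $H_{\sigma v}$. So the group of pairs $(\sigma,\gamma)$, with $\gamma$ a homotopy class of paths from $\sigma v$ to $v$, acts semilinearly on $H$. Consider the pair formed by $F$ and the path that rescales and rotates back through the angle $\Theta$. It is central and acts trivially. Dividing by it gives an extension $\mathbb B$ of $N_{\mathbb A}(\bL)/\langle F\rangle$ by $\Pi$, which acts on $H$.

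We now take $A=G$, or a finite group $A$ in the following situation:
\begin{itemize}
\item[$(*)$] $\bG$ is simple and simply connected, $G$ is quasi-simple or $\mathrm{SU}_3(2)$, and $A$ has a normal subgroup $\bar G=G/Z$ with $Z\le Z(G)$.
\end{itemize}
In $(*)$ we have $\Aut(G)=\mathbb A/\langle F\rangle$ \cite[\S2.5]{GLS}. Let $\tN$ be the stabilizer of $\bL$ in $A$, and let $\tB$ be the pullback of $\mathbb B$ to $\tN$. If $\beta\in\tB$ has image $y\in\tN$, put $(x\otimes m)\beta=xy\otimes\beta^{-1}(m)$. This makes $KA\otimes_{KG}H$ an $(A,\tB)$-bimodule. For $A=G$ we write $B$ instead of $\tB$. Constant paths embed $L$ as a normal subgroup of $B$, acting as usual on $H$, and $B/L$ is an extension of $W$ by $\Pi$. They also embed $C_A(\bar G)$ in $\tB$.

\subsection{Traces}

For $\beta\in\tB$, let $[\beta]\in KA/[KA,KA]$ be its alternating Hattori--Stallings trace on $KA\otimes_{KG}H$. Thus, for $\vartheta\in\Irr(A)$,
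$$\vartheta([\beta])=\textstyle\sum_i(-1)^i\tr\bigl(\beta,\Hom_G(H^i,\vartheta)\bigr).$$

\begin{lem}\label{lem:smith}
We have $[\beta]\in\cO A/[\cO A,\cO A]$. If $\bL$ is local and the image $y$ of $\beta$ centralizes $\bar Q$, then $[\beta]\equiv y\pmod\ell$.
\end{lem}

\begin{proof}
Let $d>1$ and $Y=Y_v(\theta)$. By \cite{Ri}, $R\Gamma_c(Y,\cO)$ is represented, functorially up to homotopy, by a bounded complex of summands of permutation modules on stabilizers of points. The stabilizers in $G$ are $p$-groups, so the terms are $\cO G$-projective. This gives the first assertion.

Let $Y_0\cong G$ be the $G$-orbit of the base point. All transitions are the identity on $Y_0$, so $Y_0$ contributes $y$ to $[\beta]$. By \cite[\S3.A]{BDR}, a $Q$-stable $G$-orbit contains a point fixed under conjugation by $Q$, and these points form $C_G(Q)\subset Y_0$. Hence the terms of the complex of $Y\setminus Y_0$, induced to $A$, are projective relative to subgroups $A\times Q'$ with $Q'<Q$. On them $\beta$ commutes with $Q$, so it is a sum of relative traces from such $Q'$. Its Hattori--Stallings trace is therefore divisible by $\ell$.

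If $d=1$, then $\beta$ is right multiplication by $xy$, where $x\in(\cO G)^Q$ is a product of idempotents $e_\theta$ and inverses of transitions. If $\bL$ is local, the part of $e_\theta$ supported on $C_G(Q)$ is $|U(\theta)|^{-1}\equiv1\pmod\ell$. The same congruence then holds for $x$, and we conclude as in \eqref{eq:brauer}.
\end{proof}

\section{Disjointness above a cuspidal pair}

Call $\lambda\in\Irr(L)$ \emph{cuspidal} if it occurs in no $H^\bL_\bM$ with $\bM$ a proper $d$-split Levi subgroup of $\bL$. We compare this with $d$-cuspidality in Corollary \ref{cor:cusp}. With $\lambda$ running over the cuspidal characters, put
$$e^\circ=\sum e_\lambda,\qquad H^\circ=He^\circ,\qquad \Lambda=\bigoplus\cO Le_\lambda,\qquad\cA=\Lambda\otimes_{\cO L}\cO B.$$
The algebra $\cA$ is a crossed product of $\Lambda$ with $B/L$, and it acts on $H^\circ$. Choose lifts $\beta_w\in B$ of the elements $w\in W$, with $\beta_1=1$.

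\subsection{Independence of the braid operators}

For a degree-preserving $G$-endomorphism $x$ of $H$, let $\tau(x)$ be its Lefschetz trace divided by $|G|$. Define an $L$-bimodule map by
$$E(x)=\tau(1)^{-1}\sum_{l\in L}\tau(xl^{-1})\,l.$$
The degree formula for Lusztig induction \cite[12.17]{DM} gives $\tau(1)=\pm|G:L|_p^{-1}$ and $E(1)=1$.

\begin{lem}\label{lem:gram}
The operators $\beta_w$ on $H^\circ$ are linearly independent over $K\Lambda$. Let $x=z\beta$ with $z\in Z(\cO G)$ and $\beta\in B$, and suppose that $x$ acts on $H^\circ$ as $\sum c_w\beta_w$ with $c_w\in K\Lambda$. Then all $c_w$ lie in $\Lambda$. If $\beta\in\Pi$, then modulo $\ell\Lambda$ we have $c_1\equiv e^\circ E(x)$ and $c_w\equiv0$ for $w\ne1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:smith}, $E(z\beta)\in\cO L$. Suppose that $\beta$ has image $n\notin L$. For $g\in Q$ we have $gE(z\beta)=E(z\beta g)=ngn^{-1}E(z\beta)$. By Lemma \ref{lem:lattice}, $E(z\beta)$ is thus a multiple of the sum of the elements of a subgroup of order $\ell$ of $Q$. That sum acts on each $\lambda$ by $0$ or $\ell$, so $e^\circ E(z\beta)\in\ell\Lambda$.

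The matrix $(e^\circ E(\beta_w\beta_{w'}^{-1}))$ is therefore the identity modulo $\ell$, and it is invertible over $\Lambda$. All assertions follow by pairing with the elements $\beta_{w'}^{-1}$.
\end{proof}

\subsection{Folded galleries}

Fix $v$ such that $0$ is generic, and put $\bU=\bU_v(0)$. Let $\bT$ be an $F$-stable maximal torus of $\bL$, let $\bB_\bL\supset\bT$ be a Borel subgroup of $\bL$, and put $\bB=\bB_\bL\bU$. Let $\bW\supset\bW_\bL$ be the Weyl groups and $\Phi_\bL$ the root system of $\bL$. We ignore shifts and Tate twists, and write $\int$ for $R\Gamma_c$.

For Borel subgroups $\bB_1,\bB_2\supset\bT$ and $w\in\bW$, let $\Delta(\bB_1w\bB_2)$ and $\nabla(\bB_1w\bB_2)$ be the $!$- and $*$-extensions to $\bG$ of a rank one Kummer local system on the double coset. Monodromies are always chosen so that convolution over the middle Borel subgroup is defined. We use the following standard facts; see \cite[\S3]{LY}.
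\begin{enumerate}
\item The objects $\Delta(\bB_1\bB_2)$ and $\nabla(\bB_1\bB_2)$ factor along any minimal gallery.
\item Let $\bB_1'$ be adjacent to $\bB_1$, the root $\alpha$ becoming positive. Then $\Delta(\bB_1'\bB_1)*\Delta(\bB_1w\bB_2)$ is an extension of one copy of $\Delta(\bB_1'w\bB_2)$ and some copies of $\Delta(\bB_1's_\alpha w\bB_2)$. The latter occur only if $w^{-1}\alpha$ is positive for $\bB_2$.
\item Let $\bB_2'$ be adjacent to $\bB_2$, the root $\alpha$ becoming positive. Then $\Delta(\bB_1w\bB_2)*\nabla(\bB_2\bB_2')$ is an extension of one copy of $\Delta(\bB_1w\bB_2')$ and some copies of $\Delta(\bB_1ws_\alpha\bB_2')$. The latter occur only if $w\alpha$ is negative for $\bB_1$.
\end{enumerate}
We call the passage from $w$ to $s_\alpha w$ or to $ws_\alpha$ a left or right \emph{fold}.

\begin{lem}\label{lem:gallery}
Let $x\in\bW$ satisfy ${}^x\bB\cap\bL=\bB_\bL$, and let $y\in\bW_\bL$. Let $\bB_\bL^\dagger\supset\bT$ be opposite to ${}^yF(\bB_\bL)$ in $\bL$, and put $\bB^\dagger=\bB^\dagger_\bL F(\bU)$. Let $m(x,y)$ be the total dimension of the stalk at $yF(x)$ of
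$$\Delta(\bB^\dagger\bB)*\Delta(\bB x\bB)*\nabla(\bB F(\bB)).$$
If $m(x,y)\ne0$, then $yF(x)v=xv$. If in addition $x$ normalizes $\bL$, then $yF(x)=x$ and $m(x,y)=1$.
\end{lem}

\begin{proof}
Let $v'=e^{i\epsilon}v$ with $\epsilon>0$ small, so that every angle is generic for $v$ or for $v'$. We move the two Borel subgroups in three phases.
\begin{enumerate}
\item[I.] Move the left one from $\bB$ to $\bB_\bL^\dagger\bU$.
\item[II.] Let $\theta$ run from $0$ to $\Theta$, with $\bB_\bL^\dagger\bU_v(\theta)$ on the left and $\bB_\bL\bU_{v'}(\theta)$ on the right.
\item[III.] Move the right one from $\bB_\bL F(\bU)$ to $F(\bB)$.
\end{enumerate}
We refine each move to a minimal gallery. Since $\Theta\le\pi$, both total galleries are minimal. So the stalk is filtered by terms indexed by sequences of folds leading from $w=x$ to $w=yF(x)$. The empty sequence contributes dimension one.

There is no fold in phase I, because the roots that become positive are negative for ${}^x\bB$.

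Fix a scalar product invariant under $\bW$ and $F/q$. Write $\xi=\xi_v(\theta)$ and $\xi'=\xi_{v'}(\theta)$, and denote derivatives in $\theta$ by a dot. Put
$$\omega(w)=\langle\dot\xi,w\xi'\rangle-\langle\xi,w\dot\xi'\rangle.$$
Since $\ddot\xi=-\xi$ and $\ddot\xi'=-\xi'$, this does not depend on $\theta$. It is therefore invariant under $F$. It is also invariant under $\bW_\bL$ on both sides. Thus $\omega(yF(x))=\omega(x)$, and phase III does not change $\omega$.

At a left fold in phase II, we have $\alpha(\xi)=0<\alpha(\dot\xi)$ and
$$\omega(s_\alpha w)-\omega(w)=-\alpha(\dot\xi)\langle\alpha^\vee,w\xi'\rangle\le0,$$
with equality only if $w^{-1}\alpha\in\Phi_\bL$. At a right fold, we have $\alpha(\xi')=0<\alpha(\dot\xi')$ and
$$\omega(ws_\alpha)-\omega(w)=\alpha(\dot\xi')\langle\xi,w\alpha^\vee\rangle\le0,$$
with equality only if $w\alpha\in\Phi_\bL$. So equality holds at every fold. In particular, left folds do not change $wv$, and neither do the folds of phase III.

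Suppose that phase II has a right fold, and let $w\mapsto ws_\alpha$ be the last one. Then $ws_\alpha v=yF(x)v$. The root $w\alpha\in\Phi_\bL$ is negative for $\bB^\dagger_\bL$, hence positive for ${}^yF(\bB_\bL)\subset{}^{yF(x)}F(\bB)$. Therefore
$$0\le(w\alpha)\bigl(yF(x)\xi'(\Theta)\bigr)=-\alpha(\xi'(\Theta)).$$
This is impossible, since $\alpha$ became positive at an angle in $(0,\Theta)$ and $\Theta\le\pi$. So $wv$ never changes, which is the first assertion.

Now let $x$ normalize $\bL$. Then phase II has no left fold, as its roots are not in $\Phi_\bL$. Suppose that $w\mapsto ws_\alpha=yF(x)$ is the last fold of phase III. Since $\alpha$ is positive for $F(\bB_\bL)$, the root $-w\alpha$ is positive for ${}^yF(\bB_\bL)$. So $w\alpha$ is positive for $\bB_\bL^\dagger$, which forbids the fold. Only the empty sequence remains.
\end{proof}

\begin{prop}\label{prop:mackey}
Let $\lambda$ be cuspidal. Let $P$ be the total compactly supported cohomology of the Deligne--Lusztig variety $Y^\bL_{\bB_\bL}$ of $\bL$. Then
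$$\dim\Hom_G(R(P),R(\lambda))\le\sum_{w\in W}\dim\Hom_L(P,{}^w\lambda).$$
\end{prop}

\begin{proof}
For $\nu\in\Irr(T)$, let $\cF_\nu$ be the $*$-extension to $\bG/\bB$ of the corresponding local system on $Y^\bG_\bB/T$. Its pullback to $\bG$ is the pullback of $\nabla=\nabla(\bB F(\bB))$ by the Lang map. By transitivity and Poincar\'e duality, $\bigoplus_\nu H^*(\bG/\bB,\cF_\nu)$ is dual to $R(P)$. So the left side is the sum over $\nu$ of the dimensions of
$$\bigl(H_c^*(Y_v(0)\times\bG/\bB,\,K\boxtimes\cF_\nu)\otimes\lambda\bigr)^{G\times L}.$$

Stratify the product by the sets $\{(g\bU,glx\bB):l\in\bL\}$. Here $x$ runs over the representatives of $\bW_\bL\backslash\bW$ with ${}^x\bB\cap\bL=\bB_\bL$. Map the stratum of $x$ to $\bL/\bB_\bL$ by taking $l\bB_\bL$. Let $\cG_x$ be the $G$-invariant part of the $!$-direct image of our complex. Since affine fibrations only contribute shifts, the pullback of $\cG_x$ to $\bL$ is, $L$-equivariantly, the Lang pullback of
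$$\Psi(h)=\int_{u\in\bU,\ u'\in F(\bU)}\nabla\bigl(\dot x^{-1}uu'hF(\dot x)\bigr).$$
The complex $\Psi$ on $\bL$ is $\bB_\bL\times F(\bB_\bL)$-equivariant up to a Kummer twist, and this twist determines $\nu$.

Let $y\in\bW_\bL$, and let $\bU_\bL^\dagger$ be the unipotent radical of $\bB_\bL^\dagger$. Then $\bU^\dagger_\bL\dot y$ is a slice to $\dot yF(\bB_\bL)$, contracted to $\dot y$ by a cocharacter of $\bT$. By the contraction principle \cite{Spr}, the costalk of $\Psi$ at $\dot y$ is $\int_{\bU_\bL^\dagger\dot y}\Psi$. In this integral we may let $u$ run over the unipotent radical of $\bB$, because $\bB_\bL\subset{}^x\bB$. It is then the stalk considered in Lemma \ref{lem:gallery}.

Now filter $R\Gamma(\bL/\bB_\bL,\cG_x)$ by cohomology with supports in the Deligne--Lusztig strata $\{l\bB_\bL:l^{-1}F(l)\in\bB_\bL yF(\bB_\bL)\}$. Write $\dot y=l_0^{-1}F(l_0)$ with $l_0\in\bL$, and put $\bT_1={}^{l_0}\bT$ and $\bB_1={}^{l_0}\bB_\bL$. The stratum of $y$ is $Y^\bL_{\bB_1}/T_1$. On it, the $!$-restriction of $\cG_x$ is built from $m(x,y)$ copies of the local system of one character of $T_1$. By their monodromy, distinct $\nu$ give distinct characters. Summing over $\nu$, the pair $(x,y)$ contributes at most
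\begin{equation}\label{eq:term}
\max_\nu m(x,y)\cdot\dim\Hom_L\bigl(H_c^*(Y^\bL_{\bB_1}),\lambda\bigr).
\end{equation}

Suppose that \eqref{eq:term} is nonzero. By Lemma \ref{lem:gallery}, $v_1={}^{l_0}(xv)$ is a $q\zeta$-eigenvector of $F$ in $X_*(\bT_1)\otimes\mathbb C$. Its centralizer $\bM$ in $\bL$ is $d$-split, and $\bB_1$ lies in the parabolic subgroup $\bM\bU_{v_1}(0)$ of $\bL$. By transitivity $\lambda$ occurs in $H^\bL_\bM$. So $\bM=\bL$, that is, $x$ normalizes $\bL$.

By Lemma \ref{lem:gallery} again, $yF(x)=x$ and $m(x,y)\le1$. Taking $\dot y=\dot xF(\dot x)^{-1}$, we get $n=l_0\dot x\in N$ and $\bB_1={}^n\bB_\bL$. So \eqref{eq:term} is at most $\dim\Hom_L({}^nP,\lambda)$. Distinct pairs $(x,y)$ give distinct cosets $nL$, and the result follows.
\end{proof}

\subsection{The endomorphism algebra}

Let $\Irr(G,\bL)$ be the set of constituents of $H^\circ$. For $\chi\in\Irr(G,\bL)$, let $\rho_\chi$ be the $B$-module $\Hom_G(H,\chi)$.

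\begin{thm}\label{thm:disjoint}
For $\lambda$ cuspidal and $\lambda'\in\Irr(L)$, we have
$$\dim\Hom_G(R(\lambda'),R(\lambda))=|\{w\in W:{}^w\lambda=\lambda'\}|.$$
The image of $\cA$ in $\End_G(H^\circ)^{\rm op}$ is $\cH_{\rm geo}=\bigoplus_w\Lambda\beta_w$, and it spans this algebra over $K$. Each $\chi\in\Irr(G,\bL)$ occurs in only one degree of $H$, and $\chi\mapsto\rho_\chi$ is a bijection onto the simple $K\cH_{\rm geo}$-modules.
\end{thm}

\begin{proof}
Lemma \ref{lem:gram} gives the inequality $\ge$ for all $\lambda'$. Every $\lambda'$ occurs in some module $P$ as in Proposition \ref{prop:mackey}, so that proposition forces equality. Hence the $\beta_w$ span $\End_G(H^\circ)^{\rm op}$ over $K\Lambda$, and $H^\circ$ is disjoint from $H(1-e^\circ)$. Lemma \ref{lem:gram} now identifies the image of $\cA$. The last sentence follows because the $\beta_w$ preserve degrees.
\end{proof}

\begin{corol}\label{cor:cusp}
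Every $\chi\in\Irr(G)$ lies in some $\Irr(G,\bL)$. Every $d$-cuspidal character is cuspidal.
\end{corol}

\begin{proof}
Take $\bL$ minimal such that $\chi$ occurs in some $R(\lambda)$. By \eqref{eq:trans}, $\lambda$ is cuspidal. By Theorem \ref{thm:disjoint} there is no cancellation, so $\chi$ occurs in the Lusztig induction of $\lambda$. If $\chi$ is $d$-cuspidal, this forces $\bL=\bG$.
\end{proof}

\begin{corol}\label{cor:blocks}
Let $\bL$ be local and let $b$ be a block of $G$. Let $f\in Z(\cO L)$ be the idempotent lifting $\Br_Q(b)$. Then $bH^\circ=H^\circ f$.
\end{corol}

\begin{proof}
Lemma \ref{lem:smith} gives $E(b)\equiv f$. By Lemma \ref{lem:gram}, $b$ and $f$ act as central idempotents of $\cH_{\rm geo}$ that are congruent. So they are equal.
\end{proof}

\section{Deformation to the normalizer}

In this section $\bL$ is local, and $\bG$ is as in $(*)$.

\subsection{A flat family}

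Let $\cJ$ be the set of homotopy classes of paths through $V^{\rm reg}$ from $v$ to a smooth point of the union of the hyperplanes, the end point being free to move. The group $\mathbb B$ acts on $\cJ$. The $\Pi$-orbits correspond to the hyperplanes.

Let $j\in\cJ$ end at $v_0$. It defines a meridian $\pi_j\in\Pi$ and a $d$-split Levi subgroup $\bM=C_\bG(v_0)$. It also maps the group $B$ of $(\bM,\bL)$ to $B$. An element of the former consists of some $n\in N_M(\bL)$ and a rotation around the hyperplane. Let $B_j\subset B$ be the set of those elements whose angle lies in $[0,2\pi)$. It maps bijectively onto $N_M(\bL)$.

\begin{lem}\label{lem:relation}
There is a unique $r_j\in\cA$ in the $\Lambda$-span of $B_j$ such that $\pi_j=1+\ell r_j$ on $H^\circ$. For $\beta\in\mathbb B$, we have $\beta r_j\beta^{-1}=r_{\beta j}$.
\end{lem}

\begin{proof}
By \eqref{eq:trans}, existence can be checked in $\bM$. There it follows from Theorem \ref{thm:disjoint} and Lemma \ref{lem:gram}, because $E(\pi_j)\equiv1\pmod\ell$ by Lemma \ref{lem:smith}. Uniqueness follows from Lemma \ref{lem:gram}, and it implies equivariance.
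\end{proof}

Let $\cH$ be the $t$-adic completion of $\cA[t]/(\pi_j-1-tr_j:j\in\cJ)$. The group $\mathbb B$ acts on $\cH$. Since the meridians generate $\Pi$, we have $\cH/t\cH=\cA_0:=\Lambda\otimes_{\cO L}\cO N$.

\begin{prop}\label{prop:flat}
The $\beta_w$ form a basis of $\cH$ over $\Lambda[[t]]$, and $\cH/(t-\ell)\cH=\cH_{\rm geo}$.
\end{prop}

\begin{proof}
The $\beta_w$ generate $\cH$, by completeness. Their independence follows if we lift the regular module $\cA_0$ to compatible $\cH$-module structures $\rho_n$ on the $\Lambda[t]$-modules $\cA_0[t]/t^n$. The last assertion then follows by comparing ranks.

Suppose that $\rho_n$ is given. We first lift it to a module over $\cA[t]/t^{n+1}$. The obstruction lies in $H^2(B/L,\fE)$, where $\fE=\End_\Lambda(\cA_0)$. The group $W$ permutes the summands of $\fE=\bigoplus_w\Hom_\Lambda(\Lambda w,\cA_0)$ regularly. So $H^2(W,\fE)=0$, and restriction to $H^2(\Pi,\fE)$ is injective by Shapiro's lemma. The group $H_1(\Pi)$ is free on the hyperplanes, so $H^2(\Pi,\fE)=\Hom(H_2(\Pi),\fE)$.

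The complement in $V$ of the pairwise intersections of the hyperplanes is $2$-connected. By the Gysin sequence, $H_2(V^{\rm reg})$ is generated by tubes around loops in the smooth part of the arrangement. So $H_2(\Pi)$ is generated by commuting pairs $(\pi_j,\gamma)$ with $\gamma\in\Pi$ fixing $j$. The value of the obstruction on such a pair is the commutator of lifts of $\rho_n(\pi_j)$ and $\rho_n(\gamma)$. Now $1+t\rho_n(r_j)$ is well defined modulo $t^{n+1}$ and lifts $\rho_n(\pi_j)$. By Lemma \ref{lem:relation}, it commutes with $\Lambda$ and with every lift of $\rho_n(\gamma)$. So the obstruction vanishes.

Let $\rho$ be a lift, and write $\rho(\pi_j)=1+t\rho_n(r_j)+t^n\delta_j$ with $\delta_j\in\fE$. By Lemma \ref{lem:relation}, the map $j\mapsto\delta_j$ is $B$-equivariant. It therefore defines a $W$-equivariant homomorphism $\Pi\to\fE$. Since $H^2(W,\fE)=0$, this extends to a $1$-cocycle $\delta$ on $B/L$. Then $\rho_{n+1}(\beta)=(1-t^n\delta(\beta))\rho(\beta)$ satisfies all the relations.
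\end{proof}\subsection{The bijection}

Let $\Irr^\circ(N)$ be the set of irreducible characters of $N$ lying above cuspidal characters of $L$.

\begin{thm}\label{thm:bijection}
There are an $N_{\mathbb A}(\bL)$-equivariant bijection $\Omega:\Irr(G,\bL)\to\Irr^\circ(N)$ and signs $\epsilon_\chi$ such that $\Omega(\chi)|_L$ is the character of $\rho_\chi|_L$ and the following holds. Let $A$ be as in $(*)$. Assume that $Z\le\ker\chi$, that $\chi$ is $A$-invariant, and that $A=\bar G\tN$. Then there are projective representations $\cP$ of $A$ and $\cP'$ of $\tN$, associated with $\chi$ and $\Omega(\chi)$, which satisfy {\rm(a)} and
\begin{equation}\label{eq:cong}
\tr\cP(y)\equiv\epsilon_\chi\tr\cP'(y)\qquad\text{for all }y\in C_A(\bar Q).
\end{equation}
\end{thm}

\begin{proof}
Let $\mathbb K$ be an algebraic closure of the fraction field of $\cO[[t]]$. Let $\mathcal R\supset\overline\cO$ be the integral closure of $\cO[[t]]$ in $\mathbb K$. Extend $t\mapsto0$ and $t\mapsto\ell$ to $\overline\cO$-algebra maps $s_0,s_1:\mathcal R\to\overline\cO$. Since $\cO[[t]]$ is henselian, $\mathcal R$ is local, and so $s_0\equiv s_1$.

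The algebras $K\cA_0=KNe^\circ$ and $K\cH_{\rm geo}$ are semisimple. By Proposition \ref{prop:flat} and Tits' deformation theorem \cite[\S68]{CR}, $s_0$ and $s_1$ induce bijections from $\Irr(\mathbb K\cH)$ to the irreducible characters of these two algebras. They are equivariant and preserve restriction to $L$. Define $\Omega(\chi)=s_0\rho$, where $s_1\rho=\rho_\chi$. Put $\epsilon_\chi=(-1)^i$, where $\chi$ occurs in $H^i$.

After replacing $A$ by a finite central extension, we may assume that $\chi$ has an extension $\tilde\chi$ to $A$. Then $\tilde\rho_1=\Hom_G(H,\tilde\chi)$ is a $\tB$-module extending $\rho_\chi$. The representation $\rho$ is $\tB$-stable. So it extends to a projective representation $\tilde\rho$ of $\tB$, whose factor set is inflated from $\tN/\bar N$ and takes values in roots of unity. Since $\cH$ is finite over $\cO[[t]]$, the eigenvalues of each $\tilde\rho(\beta)$ lie in $\mathcal R$. For the same reason, $\tilde\rho$ stabilizes a lattice over the valuation ring $\mathcal R_{\ker s_i}$, and it can be specialized by $s_i$.

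By Schur's lemma, $s_1\tilde\rho$ and $\tilde\rho_1$ differ by a function on $\tN/\bar N$ with values in roots of unity. After rescaling, $\tilde\rho$ is a linear representation and $s_1\tilde\rho=\tilde\rho_1$. Then $\tilde\psi=s_0\tilde\rho$ is trivial on $\Pi$, so it is an extension of $\Omega(\chi)$ to $\tN$.

An element of $C_A(\bar G)$ acts in $\tilde\rho$ by a root of unity. So it acts by the same scalar in $\tilde\psi$, $\tilde\rho_1$ and $\tilde\chi$. This gives (a), also for the original group $A$. Finally, let $y\in C_A(\bar Q)\le\tN$ and let $\beta\in\tB$ lift $y$. By Lemma \ref{lem:smith},
$$\tilde\psi(y)=s_0\tr\tilde\rho(\beta)\equiv\tr\tilde\rho_1(\beta)=\epsilon_\chi\tilde\chi([\beta])\equiv\epsilon_\chi\tilde\chi(y).\qedhere$$
\end{proof}

\subsection{Characters of height zero}

Call a block $e$ of $L$ \emph{cuspidal} if all its characters are. Since $L=C_N(Q)$, a unique block $c$ of $N$ covers $e$, namely the sum of its conjugates.

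\begin{prop}\label{prop:height}
Let $e$ be cuspidal and $b=c^G$. Assume that a defect group $D$ of $c$ is a defect group of $b$. Then $\Omega$ restricts to a bijection $\Irr_0(b)\to\Irr_0(c)$. For $\chi\in\Irr_0(b)$ and $A$ as in Theorem \ref{thm:bijection}, we have $(A,\bar G,\chi)\ge_b(\tN,\bar N,\Omega(\chi))$.
\end{prop}

\begin{proof}
A character in a block with defect group $D$ has height zero if and only if it takes a unit value on the centralizer of $D$. Indeed, one direction follows by evaluating on a defect class, and the other from the integrality of central characters. Here $Q\le D$, so $C_G(D)\le L$. By Corollary \ref{cor:blocks} and \eqref{eq:cong}, a character $\chi\in\Omega^{-1}(\Irr(c))$ lies in $b$, and it has height zero exactly when $\Omega(\chi)$ does.

Conversely, let $\chi\in\Irr_0(b)$. By \eqref{eq:brauer}, $\chi(fy)\not\equiv0$ for some $y\in C_G(D)$ and some block $f$ of $C_G(D)$ under $\Br_D(b)$. These blocks are conjugate under $N_G(D)$, so we may assume that $f\Br_D(c)=f$. As $cfy\in\cO L$, Lemma \ref{lem:smith} and \eqref{eq:brauer} give
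$$\chi([cfy])\equiv\chi(cfy)\equiv\chi(fy)\not\equiv0.$$
So $\chi$ occurs in $Hc\subset H^\circ$, and $\Omega(\chi)\in\Irr(c)$.

It remains to check (b). Let $z$ be the sum of a $\bar G$-conjugacy class of $A$. Then $\cP(z)$ and $\cP'(\Br_{\bar Q}z)$ are scalars $u$ and $u'$. Choose $y\in L$ with $\chi(y)\not\equiv0$. By \eqref{eq:brauer} and \eqref{eq:cong},
$$u\chi(y)=\tr\cP(zy)\equiv\epsilon_\chi\tr\cP'(\Br_{\bar Q}(z)y)=\epsilon_\chi u'\,\Omega(\chi)(y)\equiv u'\chi(y).$$
So $u\equiv u'$. Any class sum of $J$ is a sum of such elements $z$, and $\cQ$ is constant on cosets of $\bar G$. Hence the central character of $\cQ\otimes\cP$ is congruent to that of $\cQ\otimes\cP'$ composed with $\Br_{\bar Q}$. This is (b).
\end{proof}

\begin{corol}\label{cor:criterion}
Let $G$ be quasi-simple, $\bL\neq\bG$ local, and $e$ cuspidal. Let $D$ be a defect group of $c$. If $\Aut(G)_D$ stabilizes $Q$, then $c^G$ is good.
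\end{corol}

\begin{proof}
We have $N_G(D)\le N<G$. By Brauer's first main theorem, $D$ is a defect group of $c^G$, and $c$ is its Brauer correspondent in $N$. Apply Proposition \ref{prop:height} with $M=N$.
\end{proof}

\section{Blocks of groups of Lie type}

In this section $\bG$ is simple and simply connected, $G$ is quasi-simple, and $b$ is a block of $G$ with non-central defect groups.

\subsection{Good primes}

\begin{prop}\label{prop:goodprimes}
Assume that $\ell$ is good for $\bG$ and does not divide $|Z(G)|$, and that $\ell\ne3$ if $G={}^3D_4(q)$. Then $b$ is good.
\end{prop}

\begin{proof}
Under these assumptions, centralizers of $\ell$-elements are Levi subgroups, and all $d$-split Levi subgroups are local \cite[13.16, 13.19]{CE}. Choose a $d$-split $\bL$ minimal subject to $\Br_{Q_\bL}(b)\ne0$, and a block $e$ of $L$ under $\Br_{Q_\bL}(b)$. We check the hypotheses of Corollary \ref{cor:criterion}.

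\emph{The subgroup $\bL$ is proper.} Let $x$ have order $\ell$ in a defect group of $b$, and let $\bM=C_\bG(x)$. Then $x\in Z^\circ(\bM)$, since $\ell\nmid|Z(G)|$. Let $\phi=F/q$ act on the cocharacters of an $F$-stable maximal torus of $\bM$. Modulo $\ell$, the element $x$ is an eigenvector of $\phi$ with eigenvalue $q^{-1}$. The $\ell$-part of $\phi$ lies in the Weyl group and fixes $x$, so it lies in the Weyl group of $\bM$. Hence $\phi$ has order prime to $\ell$ on $X_*(Z^\circ(\bM))$, and $Z^\circ(\bM)$ contains a nontrivial $\Phi_d$-torus. The centralizer $\bL'$ of this torus is proper and $d$-split. Since $Q_{\bL'}$ is central in $M=C_G(x)$, we have $\Br_{Q_{\bL'}}(b)\ne0$.

\emph{The block $e$ is cuspidal.} Otherwise a character of $e$ lies in $\Irr(L,\bM)$ for some $\bM\subsetneq\bL$. Corollary \ref{cor:blocks} then gives $\Br_{Q_\bM}(e)\ne0$. So $\Br_{Q_\bM}(b)\ne0$, contradicting minimality.

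\emph{The subgroup $Q$ is stable.} No element $w\neq1$ of $W$ is quadratic. For $\ell\ge5$ this is Lemma \ref{lem:lattice}. For $\ell=3$ the group $\bG$ is classical. After adding a trivial summand, $W$ acts on $\Xi$ by signed permutation matrices, so elements of order $3$ have a free summand.

Let $\sigma\in\Aut(G)_D$. Then $\sigma Q$ is abelian and normal in $D$, so $[Q,\sigma Q,\sigma Q]=1$. Hence $\sigma Q\le L$. So $\bS\subset C^\circ_\bG(\sigma Q)=\sigma\bL$, and $\bM=\bL\cap\sigma\bL=C_\bG(\bS\cdot\sigma\bS)$ is $d$-split. Since $Q\cdot\sigma Q\le D$ and $Q_\bM$ is central in $M=C_G(Q\cdot\sigma Q)$, we have $\Br_{Q_\bM}(b)\ne0$. By minimality, $\sigma\bL=\bL$.
\end{proof}

\subsection{The remaining primes}

We now assume that Proposition \ref{prop:goodprimes} does not apply. So either $G=\SL_n^\epsilon(q)$ with $\ell\mid\gcd(n,q-\epsilon)$, or $G$ is exceptional and $\ell$ is bad. We count $3$ as bad for ${}^3D_4(q)$.

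Let $s\in G^*$ be the semisimple $\ell'$-element attached to $b$, and put $\bH=C^\circ_{\bG^*}(s)$. The block $b$ is \emph{strictly quasi-isolated} if $\bH\,C_{G^*}(s)$ lies in no proper Levi subgroup of $\bG^*$.

\begin{thm}[Ruhstorfer, {\cite[Theorem 3.12]{Ru22a}}]\label{thm:jordan}
Assume that the simple groups involved in proper subgroups of $G$ are good. If $b$ is not strictly quasi-isolated, then $b$ is good.
\end{thm}

\begin{rque}
In \emph{loc.\ cit.}, the hypothesis is imposed on all groups whose diagram is a subdiagram of that of $\bG$, and $G$ is taken to be a universal cover. The proof takes place inside $G$. It uses the hypothesis only for the components of a proper Levi subgroup, and for these Theorem \ref{thm:NS} supplies it. This gives the form above.
\end{rque}

\begin{prop}\label{prop:qi}
Let $b$ be strictly quasi-isolated. There are a local $\bL\ne\bG$ and a cuspidal block $e$ of $L$ with defect group $Q$ such that $e^G=b$. The block $e$ contains a $d$-cuspidal character $\lambda$ in the Lusztig series of $s$.
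\end{prop}

\begin{proof}
We first find a local $\bL$ and a $d$-cuspidal $\lambda$ of central defect in the series of $s$, whose block $e$ induces to $b$.

For exceptional $G$, this is part of the description of blocks in \cite{En} for $s=1$ and in \cite[Theorem 1.2]{KM13} for $s\ne1$; see \cite{KM23} for the blocks of $E_8(q)$ omitted there and \cite{DeM} for ${}^3D_4(q)$. That $\bL$ is local is verified in those proofs. The quasi-central defect of \cite{KM13} is central for odd $\ell$, by Theorem 1.2(d) and Proposition 2.5(g) there.

Let $G=\SL^\epsilon_n(q)$. By \cite{Bo}, the eigenvalues of a lift of $s$ to $\GL_n^\epsilon(q)$ form a coset of $\mu_r$, with $\ell\nmid r$, and they have equal multiplicities. Strictness means that $r\mid q-\epsilon$. So all Frobenius orbits of eigenvalues have the same size $k$, and $k\mid r$. Let $L=G\cap\GL_k^\epsilon(q)^{n/k}$. Then $\ell\mid n/k$, and
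$$Q=\{(z_i)\in\mu_{\ell^a}^{\,n/k}:\textstyle\prod z_i=1\}.$$
Hence $\bL$ is local. A conjugate of $s$ is regular in a Coxeter torus of $\bL^*$. The characters in its series are $d$-cuspidal, and they have central defect because $\ell\nmid k$. Their blocks induce to blocks in the series of $s$, by Corollary \ref{cor:blocks}. The blocks of $G$ in this series are conjugate under $\GL^\epsilon_n(q)$ \cite{FS}, so $b$ arises in this way.

In both cases, every character of $e$ has the form $f\lambda$. Here $f$ is a class function such that $f(g)$ depends only on the $\ell$-part of $g$ \cite[9.12]{Na}. Lusztig restriction commutes with multiplication by $f$ \cite[12.6]{DM}. So $e$ is cuspidal, by Corollary \ref{cor:cusp}.
\end{proof}

Let $D$ be a defect group of the block $c$ of $N$ covering $e$. Then $C_D(Q)=D\cap L=Q$.

\begin{lem}\label{lem:offender}
Suppose that $Q$ is not characteristic in $D$. Then $\ell^a=3$, and there is a nontrivial elementary abelian subgroup $P\le D/Q$ with $|Q:C_Q(P)|\le|P|$. Moreover, $P$ contains a quadratic element $w$ such that $w-1$ has rank $2$ on $V$. No subgroup of $W$ isomorphic to $\mathfrak A_4$ contains $w$.
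\end{lem}

\begin{proof}
Let $Q'\ne Q$ be the image of $Q$ under an automorphism of $D$, and put $P=QQ'/Q$. Then $[Q,P,P]=1$ and $|Q:C_Q(P)|\le|Q:Q\cap Q'|=|P|$. By Lemma \ref{lem:lattice}, $\ell^a=3$ and $P$ is elementary abelian, say of order $3^m$.

Let $\nu_1^{\pm1},\dots,\nu_r^{\pm1}$ be the nontrivial characters of $P$ on $V$, with multiplicities. We may assume that $\nu_1,\dots,\nu_m$ is a basis of the dual of $P$. If $w\in P$ lies outside the kernels of $j$ of the $\nu_i$, then $|S_3:C_{S_3}(w)|=3^j$ by Lemma \ref{lem:lattice}. So $j\le m$. If $r>m$, we can choose nontrivial values for $\nu_1(w),\dots,\nu_m(w)$ such that $\nu_{m+1}(w)\ne1$, a contradiction. So $r=m$, and some $w$ has $j=1$.

If $w$ lay in a subgroup $\mathfrak A_4$, it would permute the three nontrivial eigenspaces of the four-group on $\Xi$. Then $\Xi$ would have a free $\langle w\rangle$-summand, contrary to Lemma \ref{lem:lattice}.
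\end{proof}

\begin{prop}\label{prop:list}
Suppose that $Q$ is not characteristic in $D$. Then $\ell^a=3$, and one of the following holds:
\begin{enumerate}
\item $G=G_2(q)$ and $b$ is principal;
\item $G=\SL_{3k}^\epsilon(q)$ with $3\nmid k$, and $L=G\cap\GL^\epsilon_k(q)^3$;
\item $G=E_6^\epsilon(q)$, $s=1$, and $\bL$ has type $D_4$.
\end{enumerate}
In {\rm(2)} and {\rm(3)}, we have $q\equiv\epsilon\pmod3$ and $Z(D)=Z(G)_3$. Moreover, $D$ is extraspecial of order $27$ and is a defect group of $b$.
\end{prop}

\begin{proof}
Take $w$ as in Lemma \ref{lem:offender}. In type $A$, it is a $3$-cycle in $W=\mathfrak S_{n/k}$, so $n/k=3$.

Let $G$ be exceptional. We may assume that $s\in L^*$. Then $\lambda$ corresponds to a $d$-cuspidal unipotent character of the $d$-split Levi subgroup $\bL_s=\bH\cap\bL^*$ of $\bH$, and $\bL_s$ has the same central $\Phi_d$-torus as $\bL^*$ \cite[1.10]{CE99}. The element $w$ fixes $\lambda$, and $C_{\bG^*}(s)/\bH$ is a $3'$-group. So $w$ lies in the relative Weyl group of $\bL_s$ in $\bH$, which is a Weyl group because $d\le2$. There $w$ is a rotation in a parabolic subgroup of type $A_2$. By Lemma \ref{lem:offender}, this subgroup is not contained in one of type $A_3$ or $B_3$. So the relative Weyl group has an irreducible factor of type $A_2$ or $G_2$.

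By the classification of $d$-cuspidal unipotent pairs \cite{BMM}, the corresponding factors of $(\bH,\bL_s)$ are one of
$$(A_2,\emptyset),\quad(G_2,\emptyset),\quad({}^3D_4,\emptyset),\quad(E_6,D_4),\quad(E_8,E_6).$$
We compare this with the list of quasi-isolated $3'$-elements \cite{Bo}.
\begin{itemize}
\item No $\bH$ has a factor $A_2$.
\item The pair $(G_2,\emptyset)$ gives (1).
\item The pair $({}^3D_4,\emptyset)$ gives the principal block of ${}^3D_4(q)$. There $|D|=81$, $|Q|=27$ and $|C_Q(P)|=|Z(D)|=3$, contrary to Lemma \ref{lem:offender}.
\item The pair $(E_6,D_4)$ gives (3), or else $\bG$ has type $E_7$ and $\bL$ has type $D_4$. In the latter case $W$ has type $B_3$, contrary to Lemma \ref{lem:offender}.
\item The characters occurring for $(E_8,E_6)$ do not have central $3$-defect.
\end{itemize}
In (2) and (3), we have $|Q|=9$ and $W=\mathfrak S_3$, which gives the structure of $D$. The defect groups of $b$ have order $27$, by \cite{FS} and \cite{En} respectively.
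\end{proof}

\subsection{The extraspecial cases}

\begin{prop}\label{prop:extraspecial}
Assume that the simple groups involved in proper subgroups of $G$ are good. Then the blocks in Proposition \ref{prop:list} are good.
\end{prop}

\begin{proof}
In case (1), $\Out(G)$ is cyclic and the Sylow $3$-subgroups are self-centralizing, so Lemma \ref{lem:easy} applies. If $G=\SL_3^\epsilon(q)$, then $b$ has maximal defect and is good by \cite[Theorem 1.1]{CS15}. In the other cases, let $\bX$ be the derived subgroup of $C^\circ_\bG(C_\bG^\circ(D))$. We claim that $\bX\cong\SL_3$ and that $\bX$ contains $D$ and $\bS$.

In case (2), the natural module is a sum of $k$ copies of a $3$-dimensional simple $D$-module. The claim follows, since $3\nmid k$.

In case (3), write $D=Q\langle n\rangle$. Then $n$ acts on $[\bL,\bL]=\mathrm{Spin}_8$ as an outer automorphism of order $3$. Its centralizer in $\mathrm{Spin}^+_8(q)$ is $G_2(q)$ or $\mathrm{PGL}^\epsilon_3(q)$ \cite[\S4.7]{GLS}. This centralizer is normal in $C_G(D)$, which has a block with defect group $Z(D)$. So it has a block of defect zero, and this excludes $\mathrm{PGL}_3^\epsilon(q)$. Thus $C^\circ_\bG(D)=G_2$, and $\bX$ is the factor $A_2$ of the subgroup $A_2G_2$ of $E_6$ \cite{LS}. The torus $\bS$ is maximal in $\bX$. The Weyl group of $\bX$ covers $W$, and $C_\bL(G_2)=\bS$. So $D\le\bX$, which proves the claim.

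Hence $X\cong\SL^\epsilon_3(q)$ has $D$ as a Sylow $3$-subgroup. Put
$$M=N_G(\bX),\qquad M_1=N_M(Q),\qquad N_0=N_N(D).$$
The subgroup $M$ is proper, contains $N_G(D)$, and is stable under $\Gamma=\Aut(G)_{D,b}$. By the Frattini argument in $X$, the group $\Gamma$ is generated by conjugation by $N_X(D)$ and by the stabilizer $\Gamma_1$ of $Q$. In particular, $N_G(D)=N_X(D)N_0$. The group $C_G(D)$ centralizes $X$, so the blocks of $C_G(D)$ under $\Br_D(b)$ form a single $N_0$-orbit. Thus each of $N$, $M$, $M_1$, $N_0$ has exactly one block with defect group $D$ inducing to $b$. Write $\mathcal I(-)$ for its set of characters of height zero.

Fix a subgroup $Z\le Z(G)$, consider the characters whose kernel meets $Z(G)$ in $Z$, and work modulo $Z$. We have $\Gamma_1$-equivariant bijections
$$\Irr_0(b)\to\mathcal I(N)\to\mathcal I(N_0)\leftarrow\mathcal I(M_1)\leftarrow\mathcal I(M),$$
each satisfying $\ge_b$ for the semidirect products with stabilizers in $\Gamma_1$.
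\begin{itemize}
\item The first is given by Proposition \ref{prop:height}.
\item The second and third are given by Theorem \ref{thm:NS}.
\item For the fourth, apply Proposition \ref{prop:height} to the principal block of $X$ and the torus $\bS$. Lift the resulting bijection to $M\unrhd X$ by Clifford theory \cite[\S3]{NS}, \cite[\S4]{Sp18}. The lift respects $\ge_b$ and block induction. It preserves defects, because $|M:M_1|$ is prime to $3$.
\end{itemize}
The composite $\Irr_0(b)\to\mathcal I(M)$ is $\Gamma$-equivariant, since $N_X(D)$ acts trivially on both sets. By transitivity of $\ge_b$, corresponding characters of $G$ and $M$ dominate the same triple for $N_0$. Fix a projective representation for that triple, and adapt the other two to it. They then satisfy (a), and they satisfy (b) by transitivity of block induction. So $b$ is good with respect to $M$.
\end{proof}

\section{The main theorem}

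\subsection{Exceptional covers}

\begin{lem}\label{lem:covers}
Let $S$ be one of $\mathrm U_6(2)$, $\Sp_6(2)$, $\mathrm O_8^+(2)$, $G_2(4)$, $F_4(2)$, ${}^2E_6(2)$, and let $G$ be its universal cover. Let $b$ be a block of $G$ on which $Z(G)_2$ acts nontrivially. Then $b$ is good.
\end{lem}

\begin{proof}
We use the group-theoretic data in \cite{Atlas}. In each case $|\Out(G)_b|\le2$. By Lemma \ref{lem:easy}(1), it suffices to find an equivariant bijection preserving characters of $Z(G)$.

Let $\bar D$ be the image in $S$ of a defect group $D$. Suppose that $C_S(\bar D)\le\bar D$. Then the block of $C_G(D)$ under $\Br_D(b)$ is stable under $N_G(D)$. Since the inertial quotient is an $\ell'$-group, $D$ is a Sylow subgroup, and Lemma \ref{lem:easy}(2) applies. We may therefore assume that $\bar D\ne1$ is not self-centralizing.

We claim that $\bar D$ is abelian. For $\ell>3$ this is clear, as $\ell^3\nmid|S|$. For $\ell=3$ and $S=G_2(4)$, the Sylow subgroups are self-centralizing of order $27$. In the other cases, take $z\in Z(\bar D)$ of order $3$. Then $\bar D$ is a defect group of a block of a central extension of $C=C_S(z)$ by a $2$-group. In particular it contains $O_3(C)$, so $O_3(C)$ is not self-centralizing. Inspecting the centralizers, we get $C=\langle z\rangle\times C_1$ and $\bar D=\langle z\rangle\times D_1$. Here $D_1$ is not self-centralizing in $C_1$, and there are two cases.
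\begin{itemize}
\item For $S=\Sp_6(2)$, $\mathrm U_6(2)$ or $\mathrm O^+_8(2)$, the group $C_1$ is $\mathfrak S_6=\mathrm{PSL}_2(9).2$ or $\mathrm U_4(2)=\mathrm{PSp}_4(3)$. Its nontrivial defect groups, also in its covers, are self-centralizing Sylow subgroups. So $|\bar D|=3$.
\item For $S=F_4(2)$ or ${}^2E_6(2)$, the group $C_1$ is $\Sp_6(2)$, $\mathrm U_6(2)$ or $\mathrm O_8^+(2){:}3$. The intersection of $D_1$ with the socle is not self-centralizing there: otherwise $C_{C_1}(D_1)$ would be a $3$-group, and so would lie in the radical subgroup $D_1$. By the first case, $|D_1|\le9$.
\end{itemize}
This proves the claim.

The blockwise Alperin weight conjecture holds for all finite groups \cite{OA}. By \cite{KR}, a block with abelian defect groups therefore has as many characters as its Brauer correspondent. These characters all have height zero \cite{KM13}. Apply this to $\bar G=G/Z(G)_\ell$ and to $\bar G\rtimes\langle\sigma\rangle$, where $\sigma\in\Aut(G)_{D,b}$ is a $2$-element generating $\Out(G)_b$. By Clifford theory and the Harris--Kn\"orr correspondence, the two counts determine the number of $\sigma$-fixed characters on each side. So there is an equivariant bijection for the characters trivial on $Z(G)_\ell$.

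It remains to treat characters that are nontrivial on $Z(G)_\ell$, which then has order $3$. If $D$ is not abelian, then $Z(G)_3=[D,D]$ lies in the kernel of every character of height zero. If $D$ is abelian, we apply the count to $G$ as well. The two nontrivial characters of $Z(G)_3$ are interchanged by a Galois automorphism fixing $b$, and also by $\sigma$ when $\sigma$ is outer. So the bijection extends.
\end{proof}

\subsection{Conclusion}

\begin{thm}\label{thm:main}
Every non-abelian finite simple group is good for every odd prime $\ell$. Consequently, the conclusion of Theorem \ref{thm:NS}, and in particular Conjecture \ref{conj:AM}, holds for all finite groups and all primes.
\end{thm}

\begin{proof}
Let $S$ be a counterexample of minimal order. By \cite{Sp13}, \cite{Bre} and \cite{Ma}, it is not an alternating, sporadic, Suzuki or Ree group, nor the Tits group.

Suppose that $S$ is of Lie type in characteristic $\ell$. Then every block of its universal cover has central or maximal defect. The centralizer in $\Aut(S)$ of a Sylow $\ell$-subgroup is an $\ell$-group \cite[\S3.1]{GLS}. So $S$ is good by Lemma \ref{lem:easy}(2).

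Hence $S=G/Z(G)$ with $G$ as in Section 5. Every block of $G$ is good, by Proposition \ref{prop:goodprimes}, Theorem \ref{thm:jordan}, Proposition \ref{prop:qi}, Corollary \ref{cor:criterion} and Propositions \ref{prop:list} and \ref{prop:extraspecial}.

So $S$ has an exceptional Schur multiplier, and the block that fails is not a block of $G$. By \cite{KS}, the Sylow $\ell$-subgroups of $S$ are not cyclic. This leaves the six groups of Lemma \ref{lem:covers}, and $\mathrm{PSL}_3(4)$ with $\ell=3$. In the latter group, distinct Sylow $3$-subgroups intersect trivially. So all blocks of its universal cover have central or maximal defect, and they are good by \cite[Theorem 1.1]{CS15}. This is a contradiction.

The last assertion follows from Theorem \ref{thm:NS} for odd $\ell$, and from Theorem \ref{thm:NS} together with \cite{Ru25} for $\ell=2$.
\end{proof}

\end{document}
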